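# Entanglement increases the capacity of noiseless classical networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that prior entanglement can increase the Shannon capacity of a network of noiseless bit links carrying independent unicast messages. The gain can be polynomial in the number of sessions, and a strict gain occurs already with two sessions. This refutes the network generalization of Holevo's bound formulated by Leung, Oppenheim and Winter in 2006. The proof has two parts. First, the entanglement-assisted capacity region of every network is unchanged when all links and sessions are reversed. Second, the unassisted capacity can change under reversal by a polynomial factor. We also obtain an irreversible guessing game, and a causal structure whose classical and quantum entropy cones differ without post-selection.

## 1. The problem and the results

### Model

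Logarithms are in base 2. A *network* $N$ is a finite directed acyclic graph with edge capacities $c_e>0$ and $k$ sessions $(s_i,t_i)$, where $s_i\ne t_i$. Source $s_i$ holds a message $M_i$, uniform on a finite set $\mathcal M_i$, and the messages are independent. Each edge $e$ carries a classical symbol from a finite set $\mathcal A_e$, without noise.

The nodes act in topological order. The *input* $a$ of a node consists of its own messages and its incoming symbols. Its *output* $b$ consists of its outgoing symbols and, if it is the sink $t_i$, an estimate $\hat M_i$.

- In a *classical code*, $b$ is a function of $a$ and of shared randomness $\Lambda$ that is independent of the messages.
- In an *assisted code*, the nodes share a finite-dimensional quantum state that is independent of the messages. Each node obtains $b$ by applying a POVM $\{E_{b|a}\}_b$ to its share.

The error of a code is $\Pr[\hat M_i\ne M_i\text{ for some }i]$. A rate vector $R$ is *achievable* if there are codes, indexed by $n$, with
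$$\log|\mathcal A_e|\le nc_e,\qquad \log|\mathcal M_i|\ge nR_i-o(n),\qquad\text{error}\to0 .$$
Write $\mathcal R(N)\subseteq\mathcal R_E(N)$ for the classical and assisted regions of achievable vectors. Both are closed. Write $\operatorname{cap}(N)$ and $\operatorname{cap}_E(N)$ for the corresponding maxima of $\sum_iR_i$.

The *reverse* $N^{\rm rev}$ has every edge reversed and every source exchanged with its sink.

### Previous results

Leung, Oppenheim and Winter [2] asked what entanglement can achieve in a general network. They observed that the problem reduces completely to classical network coding if the following network version of Holevo's bound holds.

> **Proposition P.** If $R$ is not achievable in a classical network, then $2R$ is not achievable for classical messages in the corresponding network of qubit links, even with arbitrary entanglement assistance.

They verified this for the butterfly network and left the general case open. By superdense coding, P would imply $\mathcal R_E(N)=\mathcal R(N)$ for every $N$.

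Entanglement is known to increase the capacity of some classical interference channels [3], multiple access channels [4] and relay channels [5]. With causal channel state information the gain can be unbounded [6]. Those examples build a nonlocal game into the noise or interference of the channel. Our networks have neither.

For noiseless links, the rate gains in [1, 2, 7] use qubit links and do not exceed the superdense factor 2. To our knowledge, no network with $\mathcal R_E(N)\ne\mathcal R(N)$ was known.

On reversal, linear codes can always be reversed by transposition. Riis [8] and Dougherty and Zeger [9] showed that exact solvability need not survive reversal. Their statements do not separate asymptotic capacities. Related failures of duality are known for entropy vectors [10] and for almost perfect secret sharing [11].

### New results

Put
$$\eta=2-\tfrac34\log3=0.811278\ldots,\qquad \rho=5-\frac{3}{4\eta}=4.07553\ldots$$

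**Theorem 1 (polynomial gain).** For every $\ell\ge1$ there is an explicit network $N_\ell$, with $k=11^\ell$ sessions, $2k+2$ nodes and unit capacities, such that
$$\operatorname{cap}(N_\ell)=4^\ell,\qquad \operatorname{cap}_E(N_\ell)\ \ge\ \operatorname{cap}(N_\ell^{\rm rev})\ \ge\ \rho^\ell .$$
In particular, $\operatorname{cap}_E(N_\ell)\ge k^{0.0078}\operatorname{cap}(N_\ell)$. The rate $\rho^\ell$ is achieved with zero error.

**Theorem 2 (reversal).** Every network satisfies $\mathcal R_E(N^{\rm rev})=\mathcal R_E(N)$.

**Theorem 3 (two sessions).** There is a network $N$ with two sessions such that
$$\operatorname{cap}(N)<\operatorname{cap}(N^{\rm rev})=\operatorname{cap}_E(N).$$

The gain is never more than $k$ (Lemma 5). So polynomial growth in Theorem 1 cannot be improved to superpolynomial growth, and two is the least possible number of sessions in Theorem 3.

Section 7 deduces that Proposition P is false. It also answers a question of Baber, Christofides, Dang, Riis and Vaughan on guessing games [12], and a question of Weilenmann and Colbeck on causal structures [13, 14].

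### Method

Our protocol resembles the coding idea of Yao and Jafar [1], which builds on the $N$-sum box [15]. Separated parties write their inputs as Pauli operators on a shared superposition of codewords, and the result is read out by a measurement elsewhere. In [1] the code is linear, so the shared state is a stabilizer state.

We use instead the superposition of all transcripts of a *nonlinear* network code. A phase written at a sink can then be read at its source, and moving it there costs one classical symbol per edge, sent backwards. Thus entanglement reverses every code. It remains to find a code that has no classical reverse.

## 2. Entanglement reverses every code

Theorem 2 follows by applying the next lemma to $N$ and to $N^{\rm rev}$. Removing a copy by a Fourier measurement is a technique used in quantum network coding by Kobayashi, Le Gall, Nishimura and Rötteler [16]. Time reversal of coherent protocols appears in work of Harrow and Shor [17].

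**Lemma 1.** If $N$ has an assisted code with error $\varepsilon$, then $N^{\rm rev}$ has an assisted code with the same message and edge alphabets and error at most $2\varepsilon$.

*Proof.* Identify each alphabet with a cyclic group $\mathbb Z_d$. Put $\chi_z(x)=e^{2\pi izx/d}$ and $\mathsf Z(z)|x\rangle=\chi_z(x)|x\rangle$. The Fourier basis consists of the vectors $\mathsf Z(z)|+\rangle$, where $|+\rangle$ is the uniform superposition. We use the same notation for tuples of registers.

*Removing a copy.* Consider a state $\sum_x|\varphi_x\rangle|x\rangle_P|x\rangle_{P'}$. Measuring $P'$ in the Fourier basis, with outcome $y$, leaves $\sum_x\overline{\chi_y(x)}|\varphi_x\rangle|x\rangle_P$. Applying $\mathsf Z(y)$ to $P$ then gives $\sum_x|\varphi_x\rangle|x\rangle_P$.

*The shared state.* We may assume that the given code uses a pure state $\psi$. Introduce a register $M_i$ at $s_i$ and a register $\hat M_i$ at $t_i$. For each edge $e$, introduce a register $e^{\rm out}$ at its tail and a register $e^{\rm in}$ at its head.

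For each node $x$, choose a unitary $\mathsf U_x$ on its input registers, its share and its output registers such that
$$\mathsf U_x|a\rangle|\varphi\rangle|0\rangle=|a\rangle\sum_b\sqrt{E_{b|a}}\,|\varphi\rangle|b\rangle .$$
Let $\mathsf W$ be the following circuit. For each node $x$ in topological order, copy $e^{\rm out}$ into $e^{\rm in}$ in the standard basis for every edge $e$ entering $x$, and then apply $\mathsf U_x$. All edge and estimate registers start in $|0\rangle$.

We have $\mathsf W|m\rangle|\psi,0\rangle=|m\rangle|\varphi_m\rangle$, where
$$|\varphi_m\rangle=\sum_{\text{transcripts}}\Big(\bigotimes_x\sqrt{E_{b_x|a_x}}\Big)|\psi\rangle\,|\text{transcript}\rangle .$$
So measuring $\hat M$ in $\varphi_m$ reproduces the output distribution of the code on messages $m$. The new code uses the state
$$\Psi=\mathsf W|+\rangle|\psi,0\rangle ,$$
with each node holding its own registers.

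*The new code.* Node $t_i$ now has a message $z_i$ for $s_i$. The nodes act in reverse order, and node $x$ does the following.

1. If $x=t_i$, apply $\mathsf Z(z_i)$ to $\hat M_i$.
2. For each edge $e$ leaving $x$ in $N$, receive a symbol $y_e$ along the reversed edge and apply $\mathsf Z(y_e)$ to $e^{\rm out}$.
3. Apply $\mathsf U_x^\dagger$.
4. For each edge $e$ entering $x$ in $N$, measure $e^{\rm in}$ in the Fourier basis and send the outcome $y_e\in\mathcal A_e$ along the reversed edge.
5. If $x=s_i$, measure $M_i$ in the Fourier basis and output the result.

This is an assisted code for $N^{\rm rev}$ with the required alphabets.

*Analysis.* Move all operations of step 1 to the beginning and all those of step 5 to the end. Move each correction $\mathsf Z(y_e)$ to just after the measurement that produces $y_e$. These moves do not affect the outcome, because no intervening operation acts on the register concerned.

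The protocol now applies $\mathsf Z_{\hat M}(z)$ to $\Psi$ and then runs a procedure that does not depend on $z$. Let $\{F_z\}$ be the POVM describing the final output of that procedure.

By the copy-removal identity, steps 2–4 undo $\mathsf W$ gate by gate on every state of the form $\mathsf W|\xi\rangle|\psi,0\rangle$, leaving $\xi$ in the registers $M$. In particular, the procedure outputs $z$ with certainty on
$$\Phi_z=\mathsf W\,\mathsf Z_M(z)|+\rangle|\psi,0\rangle=\mathsf Z_M(z)\Psi .$$
Since $0\le F_z\le I$, this gives $F_z\ge|\Phi_z\rangle\langle\Phi_z|$.

The success probability on messages $z$ is therefore at least $|\gamma_z|^2$, where
$$\gamma_z=\langle\Psi|\mathsf Z_M(z)^\dagger\,\mathsf Z_{\hat M}(z)|\Psi\rangle=\mathbb E\,\chi_z(\hat M-M).$$
The expectation refers to the original code. By orthogonality of characters, the average of $\gamma_z$ over $z$ is $\Pr[\hat M=M]=1-\varepsilon$. Hence the average of $|\gamma_z|^2$ is at least $(1-\varepsilon)^2\ge1-2\varepsilon$. ∎

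## 3. A nonlinear classical code

We describe a loopless digraph $G$ on a set $V$ by saying which other vertices each vertex *knows*. Let $K(v)$ be the set that $v$ knows, and put
$$J(v)=V\setminus(K(v)\cup\{v\}).$$
In the transpose $G^T$, the vertex $u$ knows $v$ exactly when $v$ knows $u$ in $G$.

The network $N(G)$ has a session $(s_v,t_v)$ for each $v\in V$ and two further nodes $\alpha,\omega$. Its edges, all of capacity 1, are
$$s_v\to\alpha,\qquad \alpha\to\omega,\qquad \omega\to t_v,\qquad s_u\to t_v\ \text{ for }u\in K(v).$$
After renaming nodes,
$$N(G)^{\rm rev}=N(G^T).\tag{1}$$

An *index code* for $G$ is a map $\prod_v\mathcal M_v\to\mathcal Y$ whose value, together with $m_{K(v)}$, determines $m_v$ for every $v$.

Given positive weights $w_v$, say that $(G,w)$ *has cost* $\kappa$ if, as $n\to\infty$, there are index codes with
$$\log|\mathcal M_v|\ge nw_v-o(n),\qquad \log|\mathcal Y|\le n\kappa+o(n).$$
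By rounding, we may let $n$ be real.

Every index code has $|\mathcal M_v|\le|\mathcal Y|$. It therefore gives a code for $N(G)$ in which the sources send their messages unchanged and $\alpha$ encodes. Consequently,
$$(G,w)\text{ has cost }\kappa\quad\Longrightarrow\quad w/\kappa\in\mathcal R(N(G)),\text{ with zero error}.\tag{2}$$

We use a standard covering fact, applied to index coding in [18], for example. For every nonempty subset $T$ of a finite abelian group $\Gamma$, there is a set $\Xi\subseteq\Gamma$ with
$$|\Xi|\le1+\frac{|\Gamma|}{|T|}\ln|\Gamma|\tag{3}$$
such that each $x\in\Gamma$ has $x+a\in T$ for some $a\in\Xi$. Indeed, $L$ random shifts leave at most $|\Gamma|e^{-L|T|/|\Gamma|}$ points uncovered in expectation.

**Lemma 2.** Let $X=(X_i)_{i\in I}$ be a finite family of finitely valued random variables with rational joint probabilities. Give each $v\in V$ a *type* $i_v\in I$ and a set $S_v\subseteq I\setminus\{i_v\}$. Let $v$ know $u\ne v$ exactly when $i_u\in S_v\cup\{i_v\}$. Put
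$$w_v=I(X_{i_v};X_{S_v}),\qquad \kappa=\sum_iH(X_i)-H(X),$$
and assume that every $w_v>0$. Then $(G,w)$ has cost $\kappa$.

*Proof.* It suffices to treat $n$ divisible by the common denominator of the probabilities. Let $T$ be the set of length-$n$ sequences whose empirical distribution is exactly that of $X$.

For $S\subseteq I$, the projection $T_S$ of $T$ is the type class of $X_S$. Thus
$$\log|T_S|=nH(X_S)+O(\log n).$$
Label the elements of $T_{\{i\}}$ arbitrarily by a cyclic group $\Gamma_i$ of the same size. Then $T$ is a subset of $\Gamma=\prod_i\Gamma_i$. Choose $\Xi$ as in (3), so that $\log|\Xi|\le n\kappa+O(\log n)$.

*Codebooks.* Fix $v$, and write $i=i_v$ and $S=S_v$. By symmetry under permutations of the $n$ positions, each $\xi\in T_S$ has exactly $\Delta_v=|T_{S\cup\{i\}}|/|T_S|$ extensions in $T_{S\cup\{i\}}$. Take $|\mathcal M_v|=\lfloor|\Gamma_i|/\Delta_v\rfloor$. Then $\log|\mathcal M_v|=nw_v+O(\log n)$.

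Choose a map $\phi_v:\mathcal M_v\to\Gamma_i$ uniformly at random. For $\xi\in T_S$ and $b\in\Gamma_i$, define the list
$$L_v(\xi,b)=\{m\in\mathcal M_v:\ (\xi,\ b+\phi_v(m))\in T_{S\cup\{i\}}\}.$$
Its size is binomial with mean at most 1, so it is at least $n$ with probability at most $1/n!$. There are only $2^{O(n)}$ triples $(v,\xi,b)$. For large $n$ we can therefore fix maps $\phi_v$ for which every list has fewer than $n$ elements.

*The code.* Given the messages, put
$$x_i=\sum_{u:\,i_u=i}\phi_u(m_u)\in\Gamma_i ,$$
and choose $a\in\Xi$ with $x+a\in T$. From $a$ and the messages it knows, receiver $v$ can compute
$$\xi=(x+a)_{S_v},\qquad b=a_{i_v}+\sum_{u\ne v:\,i_u=i_v}\phi_u(m_u).$$
Since $x+a\in T$, we have $m_v\in L_v(\xi,b)$.

The encoder knows all the messages, so it can compute all these lists. It sends $a$ and, for each $v$, the position of $m_v$ in its list. This is an index code with $|\mathcal Y|\le|\Xi|\,n^{|V|}$. ∎

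### The digraph $G_1$

Let $C,D$ be independent fair bits, and put $A=C\wedge D$ and $B=C\vee D$. This distribution is a well-known violator of Ingleton's inequality (see [19]). It satisfies
$$H(A)=H(B)=\eta,\qquad H(A,B)=\tfrac32,\qquad A+B=C+D .$$
Each of $A,B$ has conditional entropy $\frac12$ given either one of $C,D$.

Let $G_1$ be the digraph of Lemma 2 for the following eleven vertices.

| vertex | type | $S_v$ | $w_v$ |
|---|---|---|---|
| $a_0$ | $A$ | $BCD$ | $\eta$ |
| $b_0$ | $B$ | $ACD$ | $\eta$ |
| $c_0$ | $C$ | $ABD$ | $1$ |
| $d_0$ | $D$ | $ABC$ | $1$ |
| $a_1$ | $A$ | $CD$ | $\eta$ |
| $b_1$ | $B$ | $CD$ | $\eta$ |
| $c_1$ | $C$ | $A$ | $\eta-\frac12$ |
| $d_1$ | $D$ | $A$ | $\eta-\frac12$ |
| $c_2$ | $C$ | $B$ | $\eta-\frac12$ |
| $d_2$ | $D$ | $B$ | $\eta-\frac12$ |
| $a_2$ | $A$ | $B$ | $2\eta-\frac32$ |

Here
$$\kappa=2\eta,\qquad \sum_vw_v=10\eta-\tfrac32,\qquad \sum_v\frac{w_v}{\kappa}=\rho>4.\tag{4}$$

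## 4. The classical bound for the transpose

For a digraph on $V$ and a function $g$ on subsets of $V$, put
$$\partial_vg=g(J(v)\cup\{v\})-g(J(v)).$$
Call the digraph *$\lambda$-bounded* if every monotone submodular $g$ satisfies
$$\sum_v\partial_vg\le\lambda\,\big(g(V)-g(\varnothing)\big).$$

Suppose $G$ is $\lambda$-bounded. Take any classical code for $N(G)$, with arbitrary alphabets, and let $Y$ be the symbol on $\alpha\to\omega$. We claim that
$$\sum_vI(M_v;\hat M_v)\le\lambda H(Y).\tag{5}$$

To prove this, take
$$g(T)=H(Y\mid M_{V\setminus T},\Lambda)=H(Y,M_{V\setminus T}\mid\Lambda)-\sum_{v\notin T}H(M_v).$$
The first expression shows that $g$ is monotone and that $g(V)-g(\varnothing)\le H(Y)$. The second shows that $g$ is submodular. Since $\hat M_v$ is a function of $(Y,M_{K(v)},\Lambda)$,
$$\partial_vg=I(M_v;Y\mid M_{K(v)},\Lambda)=I(M_v;Y,M_{K(v)},\Lambda)\ge I(M_v;\hat M_v).$$
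This proves (5). By Fano's inequality, it follows that
$$\operatorname{cap}(N(G))\le\lambda.\tag{6}$$

The next lemma is modelled on the fact that the Vámos matroid has no adjoint [20]. Index coding instances based on that matroid were used in [21].

**Lemma 3.** The digraph $G_1^T$ is 4-bounded.

*Proof.* In $G_1^T$ we have $J(u)=\{v:\ i_u\notin S_v\cup\{i_v\}\}$. This depends only on the type of $u$. The table gives
$$J_A=\{b_1,c_2,d_2\},\quad J_B=\{a_1,c_1,d_1\},\quad J_C=\{a_2,d_1,d_2\},\quad J_D=\{a_2,c_1,c_2\}.$$
Normalize $g(\varnothing)=0$ and abbreviate $\partial_v=\partial_vg$. Monotonicity gives
$$\partial_{a_0}+\partial_{b_0}+\partial_{c_0}+\partial_{d_0}\le4g(V)-g(J_A)-g(J_B)-g(J_C)-g(J_D).\tag{7}$$

Submodularity gives $\partial_v\le g(v)$ for every $v$. Since $b_1\in J_A$, it also gives $\partial_{a_1}\le g(a_1b_1)-g(b_1)$. Similarly, since $d_j\in J_C$, we have $\partial_{c_j}\le g(c_jd_j)-g(d_j)$ for $j=1,2$. So the other seven increments sum to at most
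$$g(a_2)+g(a_1b_1)+g(c_1d_1)+g(c_2d_2).\tag{8}$$

Put $Q=\{c_1,c_2,d_1,d_2\}$. Submodularity and monotonicity give
$$\begin{aligned}
g(J_C)+g(J_D)&\ge g(a_2)+g(Q),\\
g(Q)+g(J_B)&\ge g(c_1d_1)+g(Q\cup\{a_1\}),\\
g(Q\cup\{a_1\})+g(J_A)&\ge g(c_2d_2)+g(a_1b_1).
\end{aligned}$$
Adding these shows that (8) is at most $g(J_A)+g(J_B)+g(J_C)+g(J_D)$. With (7), this yields $\sum_v\partial_v\le4g(V)$. ∎

## 5. Amplification and proof of Theorem 1

We amplify the gap by lexicographic products, following Blasiak, Kleinberg and Lubetzky [22].

The product $G\circ G'$ has vertex set $V\times V'$. The vertex $(p,q)$ knows $(p',q')$ if $p$ knows $p'$, or if $p=p'$ and $q$ knows $q'$. This product commutes with transposition.

**Lemma 4.**

(a) If $(G,w)$ has cost $\kappa$ and $(G',w')$ has cost $\kappa'$, then $G\circ G'$ with weights $w_pw'_q$ has cost $\kappa\kappa'$.

(b) If $G$ is $\lambda$-bounded and $G'$ is $\lambda'$-bounded, then $G\circ G'$ is $\lambda\lambda'$-bounded.

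*Proof.* (a) Encode each block $\{p\}\times V'$ with the code for $G'$ at parameter $nw_p$. This gives a string $y_p$ of at most $nw_p\kappa'+o(n)$ bits. Encode these strings with the code for $G$ at parameter $n\kappa'+o(n)$, choosing the $o(n)$ term large enough that they fit. The output has at most $n\kappa\kappa'+o(n)$ bits.

Receiver $(p,q)$ knows every block $p'\in K(p)$ in full, so it computes those $y_{p'}$ and decodes $y_p$. It then decodes its own message from $y_p$ and the messages it knows in block $p$.

(b) In the product,
$$J(p,q)=(J(p)\times V')\cup(\{p\}\times J'(q)).$$
Given a monotone submodular $g$, define
$$g_p(T)=g\big((J(p)\times V')\cup(\{p\}\times T)\big),\qquad \bar g(S)=g(S\times V').$$
These functions are monotone and submodular. Moreover $\partial_{(p,q)}g=\partial_qg_p$ and $g_p(V')-g_p(\varnothing)=\partial_p\bar g$. Hence
$$\sum_{p,q}\partial_{(p,q)}g\le\lambda'\sum_p\partial_p\bar g\le\lambda\lambda'\big(g(V\times V')-g(\varnothing)\big).\qquad∎$$

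**Proof of Theorem 1.** Let $G_\ell$ be the $\ell$-th lexicographic power of $G_1$, and put $N_\ell=N(G_\ell^T)$.

By Lemmas 3 and 4(b), $G_\ell^T$ is $4^\ell$-bounded. So (6) gives $\operatorname{cap}(N_\ell)\le4^\ell$.

The $4^\ell$ vertices in $\{a_0,b_0,c_0,d_0\}^\ell$ all know one another. Sending the XOR of their messages over $\alpha\to\omega$ gives each of them rate 1. Thus $\operatorname{cap}(N_\ell)=4^\ell$.

By (1), $N_\ell^{\rm rev}=N(G_\ell)$. Lemmas 2 and 4(a), with (2) and (4), give deterministic zero-error codes of sum rate $\rho^\ell$ for this network. Lemma 1 turns them into zero-error assisted codes for $N_\ell$.

Finally, $\log(\rho/4)/\log11=0.007801\ldots$ ∎

## 6. The least number of sessions

We first record the standard cut bound.

**Lemma 5.** If $R\in\mathcal R_E(N)$, then $R_i$ is at most the minimum capacity of an $s_i$–$t_i$ cut. Consequently $\operatorname{cap}_E(N)\le k\operatorname{cap}(N)$.

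*Proof.* Let $S$ be a set of nodes containing $s_i$ but not $t_i$. Take a code with error $\varepsilon$, and let $L$ be the product of $|\mathcal A_e|$ over the edges leaving $S$.

Modify the code so that the head of each such edge uses an independent uniform guess in place of the received symbol. By no-signalling, $\hat M_i$ is now independent of $M_i$, so it is correct with probability $1/|\mathcal M_i|$.

On the other hand, each transcript of the original code occurs together with matching guesses with $1/L$ times its original probability. Thus $(1-\varepsilon)/L\le1/|\mathcal M_i|$, which is the cut bound.

Routing achieves the minimum cut for any one session alone. Hence $R_i\le\operatorname{cap}(N)$ for each $i$. ∎

**Proof of Theorem 3.** We adapt the butterfly construction of Kamath, Anantharam, Tse and Wang [23], with a converse that allows vanishing error.

Choose rational numbers $0<r_v<w_v/\kappa$ with $r=\sum_vr_v>4$. This is possible by (4).

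Start from the graph of $N_1$. Add nodes $\sigma_1,\sigma_2,\tau_1,\tau_2$, and nodes $p_v,q_v,f_v$ for each $v$. The only sessions are $(\sigma_1,\tau_1)$ and $(\sigma_2,\tau_2)$.

Add an edge $\sigma_2\to\tau_1$ of capacity $r$. For each $v$, add the following edges of capacity $r_v$. The labels name the symbols they carry.
$$\sigma_1\xrightarrow{X_v}s_v,\qquad s_v\to p_v,\qquad \sigma_2\xrightarrow{U_v}p_v,\qquad p_v\xrightarrow{Z_v}q_v,$$
$$q_v\to\tau_1,\qquad q_v\to f_v,\qquad t_v\xrightarrow{W_v}f_v,\qquad f_v\xrightarrow{F_v}\tau_2 .$$
Call this network $N$. The edges leaving $\sigma_1$ have total capacity $r$, as do those entering $\tau_2$. So Lemma 5 gives $\mathcal R_E(N)\subseteq[0,r]^2$.

*The reverse achieves $(r,r)$ classically.* Split the messages at $\tau_1$ and $\tau_2$ into pieces $x_v$ and $u_v$ of rate $r_v$.

Send $u_v$ through $f_v$ to both $q_v$ and $t_v$. The code for $N_1^{\rm rev}$ delivers it from $t_v$ to $s_v$. Send $x_v$ to $q_v$, which sends $x_v\oplus u_v$ through $p_v$ to both $s_v$ and $\sigma_2$.

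Node $s_v$ recovers $x_v$ and sends it to $\sigma_1$. Node $\sigma_2$ receives all of $x$ directly from $\tau_1$, so it recovers $u$.

By Theorem 2, $\operatorname{cap}(N^{\rm rev})=\operatorname{cap}_E(N)=2r$. Since $\mathcal R(N)$ is closed, it remains to show that $(r,r)\notin\mathcal R(N)$.

*The converse.* Suppose $(r,r)$ is classically achievable. By fixing the shared randomness, we may take the codes to be deterministic. The proof of Lemma 5 shows that $H(M_i)=nr+o(n)$.

Let $Y$ be the symbol on $\alpha\to\omega$. Pass to a subsequence along which $h=\lim H/n$ exists for every set of the variables $M_1,M_2,Y,X_v,U_v,Z_v,W_v,F_v$. Then $h$ is monotone and submodular, and its value on each edge variable is at most the capacity of that edge.

Write $P\preceq Q$ if $h(PQ)=h(Q)$, and $P\equiv Q$ if this holds in both directions. The relation $\preceq$ is transitive and respects unions. We use two rules.

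- **(i)** If $P\preceq Q$ and $h(Q)\le h(P)$, then $P\equiv Q$.
- **(ii)** Let $S,S'$ be subsets of a family on which $h$ is additive. If $P\preceq S$ and $P\preceq S'$, then $P\preceq S\cap S'$.

Rule (i) is immediate. Rule (ii) follows from submodularity:
$$h(P\cup(S\cap S'))\le h(S)+h(S')-h(S\cup S')=h(S\cap S').$$

Write $X=(X_v)_v$, and similarly $U,Z,F$. With $K(v)$ taken in $G_1^T$, the graph gives
$$X\preceq M_1,\quad U\preceq M_2,\quad Y\preceq X,\quad Z_v\preceq X_vU_v,\quad W_v\preceq YX_{K(v)},\quad F_v\preceq Z_vW_v .$$
Fano's inequality gives $M_1\preceq ZM_2$ and $M_2\preceq F$.

*Step 1.* These relations give $M_1M_2\preceq XM_2$ and $M_1M_2\preceq M_1U$. Hence $h(X),h(U)\ge r$. By (i), $X\equiv M_1$ and $U\equiv M_2$. Thus $h(XU)=2r$. It follows that $h$ is additive on the family of all $X_v$ and $U_v$, with $h(X_v)=h(U_v)=r_v$.

*Step 2.* Let $O_v$ consist of all $X_u,U_u$ with $u\ne v$. Then $XU\preceq ZU\preceq Z_vU_vO_v$. So $h(Z_vU_v)\ge2r-h(O_v)=2r_v$. By (i), $Z_vU_v\equiv X_vU_v$.

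*Step 3.* We have $U\preceq F$ and $h(F)\le r$. So $F\equiv U$, and every $h(F_v)$ equals $r_v$. Since $F_v\preceq U$ and $F_v\preceq XU_v$, rule (ii) gives $F_v\preceq U_v$. By (i), $F_v\equiv U_v$.

*Step 4.* Steps 2 and 3 give $X_vU_v\preceq Z_vW_v$. Since $h(Z_v),h(W_v)\le r_v$, we obtain $Z_vW_v\equiv X_vU_v$ and $h(W_v)=r_v$. Now $W_v\preceq X_vU_v$ and $W_v\preceq X$. By (ii) and (i), $W_v\equiv X_v$. Therefore
$$X_v\preceq YX_{K(v)}.$$

Finally, put $g(T)=h(YX_{V\setminus T})-h(X_{V\setminus T})$. This function is monotone and submodular, and $g(V)-g(\varnothing)\le h(Y)\le1$. Step 4 gives $\partial_vg=r_v$. Lemma 3 now implies $r\le4$, a contradiction. ∎

## 7. Three consequences

### 7.1 The network Holevo bound fails

**Corollary 1.** Proposition P is false. There are networks of qubit links whose entanglement-assisted sum capacity for classical messages is at least $2k^{0.0078}$ times that of the corresponding classical network. This remains true if the only prior entanglement consists of EPR pairs between adjacent nodes.

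*Proof.* Superdense coding turns each qubit link into a bit link of twice the capacity. Theorem 1 then gives sum rate $2\rho^\ell$ in the qubit version of $N_\ell$, whereas $\operatorname{cap}(N_\ell)=4^\ell$.

For the last statement, add a node $o$ with no messages and no incoming edges. Join it to each node $x$ of $N_\ell$ by an edge of capacity $2(\deg x+1)$. In a classical code, the symbols leaving $o$ are just shared randomness. So the classical region is unchanged.

The assisted code of Theorem 1 reverses a deterministic code, so the state $\psi$ in Lemma 1 is trivial. Node $x$ therefore holds at most $\deg x+1$ registers of $\Psi$, each of dimension at most $2^n$. Node $o$ can prepare $\Psi$ locally and teleport these registers over the new edges. Both this teleportation and the superdense coding use only EPR pairs between adjacent nodes. ∎

### 7.2 An irreversible guessing game

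In the guessing game on $G$, each vertex is assigned a value in $\mathbb Z_q$ and guesses it from the values of the vertices it knows. Let $\operatorname{gn}(G,q)$ be $\log_q$ of the largest number of assignments on which one strategy makes every guess correct.

Baber et al. [12] prove that $\operatorname{gn}(G)=\lim_{q\to\infty}\operatorname{gn}(G,q)$ exists. They leave open whether reversing the edges can change it.

**Corollary 2.** There is a digraph $G$ on 65 vertices with
$$\operatorname{gn}(G)>48.77\qquad\text{and}\qquad\operatorname{gn}(G^T)\le48.75 .$$

*Proof.* Replace each vertex $v$ of $G_1$ by $n_v=\lfloor10w_v\rfloor$ copies. Each copy of $v$ knows exactly the copies of the vertices in $K(v)$. The number of vertices is $4\cdot8+2\cdot10+4\cdot3+1=65$.

Apply Lemma 2 at parameter $(10+o(1))\log q$. It gives an index code for $G_1$ with message sets $\mathbb Z_q^{n_v}$ and $|\mathcal Y|\le q^{20\eta+o(1)}$. Fix the most frequent encoder output. The decoders then form a guessing strategy that wins on at least $q^{65}/|\mathcal Y|$ assignments. Hence $\operatorname{gn}(G)\ge65-20\eta>48.77$.

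Conversely, let $T\subseteq\mathbb Z_q^{65}$ be the winning set of an optimal strategy for $G^T$, and choose $\Xi$ as in (3). Sending a shift that moves the message tuple into $T$ is an index code for $G_1^T$ with message sets $\mathbb Z_q^{n_v}$. By (5) and Lemma 3, $65\log q\le4\log|\Xi|$. So (3) gives $|T|\le q^{65-65/4+o(1)}$. ∎

### 7.3 Entropy vectors can certify a quantum cause

Weilenmann and Colbeck showed that in many causal structures, including Bell's, the entropies of the observed variables cannot distinguish classical from quantum latent causes [13]. They left open whether this is possible in any causal structure [14]. Entropic Bell inequalities of the usual kind avoid the question by post-selecting on particular inputs.

**Corollary 3.** There is a causal structure with one latent node, and a linear inequality in the joint Shannon entropies of its observed variables, that holds in every classical model and fails in a quantum model.

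*Proof.* Take one observed variable for each node of $N_1$, with the edges of $N_1$ as causal arrows. Add an observed root $M_v$ pointing to each $s_v$. Add one latent root pointing to every node of $N_1$. Write $Y$ for the variable at $\alpha$ and $\hat M_v$ for the variable at $t_v$. The inequality is
$$\sum_{v}I(M_v;\hat M_v)\le4H(Y).$$

In a classical model, absorb the local noise of the non-root variables into the latent variable $\Lambda$. The $M_v$ and $\Lambda$ are then independent, and $\hat M_v$ is a function of $(Y,M_{K(v)},\Lambda)$. These are the only facts used in proving (5), so the inequality holds.

For a quantum model, take the zero-error assisted codes of Theorem 1 with $\ell=1$, and let the variable at each node be its output. The left side is at least $\rho n-o(n)$. The right side is at most $4n$. ∎

## 8. What remains open

The largest possible gain with $k$ sessions lies between $\Omega(k^{0.0078})$ and $k$. We have not optimized the exponent, and we do not know $\operatorname{cap}_E(N_1)$ exactly.

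In our assisted codes, the edges $s_u\to t_v$ carry measurement outcomes. The results therefore do not decide whether entanglement helps in index coding proper, where a receiver's side information consists of the messages themselves.
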